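\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}

\title[Time-like extremal surfaces down to scaling]
{Well-posedness of the time-like extremal surfaces in Minkowski spaces down to the scaling exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy problem for time-like extremal graphs of dimension $1+n$ in the Minkowski space of dimension $1+n+m$ is locally well-posed when $n\ge4$ and the first derivatives of the graph belong to $H^s$, $s>n/2$. The data may be large, the co-dimension $m$ is arbitrary, and the range of $s$ is optimal. When $n\ge5$, the problem is also globally well-posed for data that are small in the scale-invariant space $\dot B^{n/2}_{2,1}$.
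\end{abstract}
\maketitle

\section*{Introduction}

Let $\eta$ be the Minkowski metric of $\R^{1+n+m}$, and let $X(t,x)$, $(t,x)\in\R\times\R^n$, be a time-like surface with induced metric $g_{\alpha\beta}=\eta(\partial_\alpha X,\partial_\beta X)$. The surface is extremal when its area is stationary, that is, when
\begin{equation}\label{eq:ext}
\partial_\alpha\big(\sqrt{-\det g}\,g^{\alpha\beta}\partial_\beta X\big)=0 .
\end{equation}
We study graphs $X=(t,x,u(t,x))$, with $u$ valued in $\R^m$. By a \emph{datum} we mean a pair $f=(u_1,\nabla u_0)$, which prescribes the space-time gradient $\partial u$ at $t=0$. It is uniformly time-like if
$$
\gamma(f)=\inf_{\R^n}\big(1-u_1^T(I_m+\nabla u_0\nabla u_0^T)^{-1}u_1\big)>0 .
$$

Duan \cite{Du} rewrote \eqref{eq:ext} for graphs as a symmetric hyperbolic system whose matrices are linear in the unknown $W$, and deduced local well-posedness in $H^s$ for $s>n/2+1$. On time-like graphs, $W$ and $\partial u$ are smooth functions of each other, and all Sobolev exponents below refer to these quantities. The scaling $u\mapsto r^{-1}u(rt,rx)$ singles out the exponent $n/2$. Our purpose is to close the gap of one derivative between $n/2$ and $n/2+1$.

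\begin{theorem}\label{main}
Let $n\ge4$, $m\ge1$, $s>n/2$ and $R,\gamma>0$. Let $\cD$ be the set of data with $\|f\|_{H^s}<R$ and $\gamma(f)>\gamma$. There is $T=T(n,m,s,R,\gamma)>0$ such that, for $f\in\cD\cap H^\infty$, the smooth solution of \eqref{eq:ext} exists and is uniformly time-like on $[0,T]$. The map $f\mapsto\partial u$ has a unique continuous extension
$$\cD\longrightarrow C([0,T];H^s).$$
This extension is bounded, yields time-like weak solutions of \eqref{eq:ext}, and preserves $H^{s'}$ regularity for all $s'>s$. On an $H^s$ neighborhood of each datum, it is Lipschitz from $L^2$ to $C([0,T];L^2)$.
\end{theorem}

The statement is false for $0\le s\le n/2$ (Section \ref{sec:opt}). From dimension five on, the exponent $n/2$ is nevertheless attained in the Besov scale, and globally in time.

\begin{theorem}\label{global}
Let $n\ge5$ and $m\ge1$. There is $\ve_*>0$ such that every datum $f\in H^\infty$ with $\|f\|_{\dot B^{n/2}_{2,1}}<\ve_*$ generates a global smooth time-like solution. The map $f\mapsto\partial u$ extends continuously to all data of $L^2\cap\dot B^{n/2}_{2,1}$ satisfying the same smallness condition, with values in $C_b([0,\infty);L^2\cap\dot B^{n/2}_{2,1})$, and
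$$
\sup_t\|\partial u(t)\|_{\dot B^{n/2}_{2,1}}\le C\|f\|_{\dot B^{n/2}_{2,1}},\qquad
\sup_t\|\partial u(t)-\partial u'(t)\|_{L^2}\le C\|f-f'\|_{L^2}.
$$
\end{theorem}

For general quasilinear wave equations with $3\le n\le5$, Smith and Tataru \cite{ST2} obtained $s>n/2+1/2$. For extremal hypersurfaces, Ai, Ifrim and Tataru \cite{AIT} reached $s>n/2+1/4$ if $n\ge3$, and $s>n/2+3/8$ if $n=2$. The best result known to us for $n\ge3$ is due to Moschidis and Rodnianski \cite{MR}: $s>n/2+1/6$ in any co-dimension, proved for $n=3$, with the remark that the proof extends to $n\ge4$. The number $1/6$ is the loss in Tataru's Strichartz estimates \cite{Ta} for metrics with $\partial g\in L^1L^\infty$; see also \cite{ST1}. The scaling exponent was reached by Wang and Zhou \cite{WZ1} for radial hypersurfaces with $n=2$. Global solutions for small, smooth and decaying data were constructed in \cite{Bre,Li,AAI}, and an analogue of Theorem \ref{global} for the skew mean curvature flow is in \cite{SZZ}. As in \cite{AIT}, our rough solutions are unique as limits of smooth ones. We claim nothing for $n\le3$, nor for the solutions of Duan's system that do not come from a surface.

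The proof has two steps. The first replaces Strichartz estimates by a bilinear $L^2$ estimate, which requires only one derivative of the metric and loses nothing when $n\ge5$. It comes from an interaction Morawetz identity \cite{CKSTT}. The use of density--flux identities and translation-invariant bilinear estimates in quasilinear problems follows Ifrim and Tataru \cite{IT2}. Related ideas are the div-curl method for waves \cite{WZ1,WZ2} and the loss-free spectral cluster bounds for Lipschitz metrics \cite{KST}.

The second step is to find coordinates in which $\partial g$ is quadratic in the curvature of the surface. This principle, and the covariant formulation, are taken from \cite{MR}, but our gauge is different. We lift the solution to the family of solutions with regularized data, as in \cite{AIT,IT1}. We then transport the coordinates and the normal frame orthogonally along this family, in the spirit of Tao's caloric gauge \cite{Tao}.

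\section{Extremal surface equations for a graph}

\subsection{The small data problem}

We work on $\Omega=[0,1]\times\R^n$, $n\ge4$, and write $L^pL^q$ for $L^p_tL^q_x(\Omega)$. A function is \emph{regular} if it belongs to $H^\infty(\Omega)$. In any dimension, $\chi$ is a smooth radial function with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For real $\mu>0$, set
$$P_{\le\mu}=\chi(D_x/\mu),\qquad P_{>\mu}=1-P_{\le\mu},\qquad P_\mu=P_{\le\mu}-P_{\le\mu/2}.$$
We fix $\delta\in[0,1/2)$, \emph{with $\delta>0$ if $n=4$}, and put
$$
\varpi(\mu)=\mu^{n/2}(1+\mu)^\delta,\qquad
\|f\|_{\cB}=\sum_{\mu\in2^{\mathbb Z}}\varpi(\mu)\|P_\mu f\|_{L^2}.
$$

In view of large data, we consider graphs over a tilted plane. Let $\iota:\R^{1+n}\to\R^{1+n+m}$ be a linear isometric embedding of Minkowski spaces, transversal to the vertical space $\{0\}\times\R^m$. Consider the surface $\iota(t,x)+(0,u(t,x))$, with $\partial u$ small. Its mean curvature is the normal part of $(0,g^{\alpha\beta}\partial_\alpha\partial_\beta u)$, and the normal projection is injective on vertical vectors. So \eqref{eq:ext} reads
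\begin{equation}\label{eq:graph}
g^{\alpha\beta}(\partial u)\,\partial_\alpha\partial_\beta u=0 .
\end{equation}

We use the following classical facts \cite{HKM,Ma}. A uniformly time-like datum in $H^s$, $s>n/2+1$, has a unique local solution, which depends continuously on it. The solution continues, and keeps any higher regularity, while it remains uniformly time-like and $\partial u$ remains bounded in $H^s$. Existence on $[0,1]$ is an open condition on the datum, and regular solutions depend smoothly on parameters.

We let $\iota$ range over a compact set and fix an integer $K\ge4n$. Implicit constants may depend on this set and on $n,m,\delta,K$. Both theorems will follow from the next statement.

\begin{proposition}\label{small}
Let $\ve>0$ be small enough. Let $\cD_0$ be the set of data $f\in L^2$ with $\|f\|_\cB<\ve^2$ whose Fourier transform has compact support in $\R^n\setminus\{0\}$. For $f\in\cD_0$, \eqref{eq:graph} has a regular solution on $\Omega$, and $Sf=\partial u$ satisfies $|Sf|\les\ve$. Moreover, for $f,f'\in\cD_0$, $\lambda>0$ and $0\le k\le K$,
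\begin{align}
\|Sf-Sf'\|_{L^\infty L^2}&\les\|f-f'\|_{L^2},\label{eq:lip}\\
\|\partial_x^k(SP_{\le2\lambda}f-SP_{\le\lambda}f)\|_{L^\infty L^2}&\les\lambda^k\|1_{\lambda\le|D|\le4\lambda}f\|_{L^2}.\label{eq:dyad}
\end{align}
\end{proposition}

\subsection{Covariant form}

Let $A$ be the second fundamental form. On tensors, $\nabla$ denotes the covariant derivative of the tangent and normal bundles, and $*$ a linear combination of contractions. By the equations of Gauss and Ricci, both curvatures have the form $A*A$. Simons' identity on an extremal surface and the Jacobi equation are
$$
\nabla^\alpha\nabla_\alpha A=A*A*A,\qquad \nabla^\alpha\nabla_\alpha\psi=A*A*\psi .
$$
The second holds for the normal part $\psi$ of any variation through extremal surfaces. We call such a $\psi$ a Jacobi field. Commuting derivatives, we find for $\mathsf T=A$ or $\psi$, and $k\ge1$, that
\begin{equation}\label{eq:comm}
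\nabla^\alpha\nabla_\alpha\nabla^{k-1}\mathsf T\ \text{ and }\ [\nabla_\alpha,\nabla_\beta]\nabla^{k-1}\mathsf T
\ \text{ have the form}\sum_{a+b+c=k-1}\nabla^aA*\nabla^bA*\nabla^c\mathsf T .
\end{equation}

\section{Waves on a rough metric}

\subsection{The bilinear estimate}

A smooth metric $g$ on $\Omega$ with bounded derivatives is \emph{admissible} if $|g^{-1}-\eta^{-1}|\le\kappa$. Here $\eta$ is the metric of $\R^{1+n}$, and the small constant $\kappa=\kappa(n,\delta)$ is fixed in Appendix B. For a regular real one-form $U$, set $U^y(t,x)=U(t,x+y)$ and
\begin{gather*}
D_gU=\big(g^{\alpha\beta}\partial_\alpha U_\beta,\ \partial_\alpha U_\beta-\partial_\beta U_\alpha\big),\\
[U]_g^2=\|U\|_{L^\infty L^2}^2+\sup_{y,y'\in\R^n}\int_\Omega\big(|D_gU|+|\partial g||U^{y'}|\big)|U^y| .
\end{gather*}
The same definition applies to finite families of one-forms.

\begin{proposition}\label{bil}
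For admissible metrics $g,h$, regular one-forms $U,V$ and $\mu>0$,
$$
\big\|\,|P_{\le\mu}U|\,|V|\,\big\|_{L^2(\Omega)}\les\mu^{-1/2}\varpi(\mu)\,[U]_g\,[V]_h .
$$
\end{proposition}

The proof is independent of the rest of the paper and is given in Appendices A and B.

\subsection{Four norms and the energy inequality}

Let $(h,V)$ range over all pairs with $h$ admissible and $[V]_h\le1$. For functions on $\Omega$, define
\begin{align*}
\|F\|_\cM&=\sup_{(h,V)}\|\,|F||V|\,\|_{L^2},&
\|F\|_\cL&=\sup_{(h,V)}\int_\Omega|F||V|^2,\\
\|F\|_\cE&=\sup_{\|F'\|_\cM\le1}\|FF'\|_{L^2},&
\|F\|_\cN&=\sup_{\|F'\|_\cE\le1}\int_\Omega|FF'| .
\end{align*}
These play the roles of $L^2L^\infty$, $L^1L^\infty$, $L^\infty L^2$ and $L^1L^2$, respectively. They are monotone in $|F|$, are invariant under translations in $x$, and obey Minkowski's integral inequality. Hence, in each of them,
\begin{equation}\label{eq:LP}
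\|P_{\le\nu}F\|\les\|F\|,\quad\|P_{>\nu}F\|\les\nu^{-1}\|\partial_xF\|,\quad\|P_\nu F\|\les\nu^{-1}\|P_\nu\partial_xF\| .
\end{equation}
The definitions give at once
\begin{gather*}
\|F\|_\cM\le\|F\|_{L^2L^\infty},\quad\|F\|_\cL\le\|F\|_{L^1L^\infty},\quad\|F\|_{L^\infty L^2}\le\|F\|_\cE,\quad\|U\|_\cE\les[U]_g,\\
\|FF'\|_\cL\le\|F\|_\cM\|F'\|_\cM,\quad\|FF'\|_{L^2}\le\|F\|_\cM\|F'\|_\cE,\quad\|FF'\|_\cN\le\|F\|_\cM\|F'\|_{L^2}.
\end{gather*}
In particular, regular functions have finite $\cM$, $\cL$ and $\cE$ norms. Proposition \ref{bil} becomes
\begin{equation}\label{eq:str}
\|P_{\le\mu}U\|_\cM\les\mu^{-1/2}\varpi(\mu)[U]_g .
\end{equation}

\begin{lemma}\label{energy}
{\rm(i)} Let $g$ be admissible and $U$ regular. Suppose $|\partial g|\le\Theta$ and $|D_gU|\le\Theta|U|+F$, with $\|\Theta\|_\cL$ small enough. Then $[U]_g\les\|U(0)\|_{L^2}+\|F\|_\cN$.

{\rm(ii)} If $\Phi$ is a diffeomorphism of $\Omega$ with $\|d\Phi-I\|_{L^\infty}$ small enough, then $\|F\circ\Phi^{-1}\|_{L^\infty L^2}\les\|F\|_\cE$ for every $F$.
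\end{lemma}

\begin{proof}
Raise indices with $g$. The tensor $T^{\alpha\beta}=U^\alpha U^\beta-\frac12g^{\alpha\beta}U^\nu U_\nu$ satisfies
\begin{equation}\label{eq:divT}
|\partial_\alpha T^{\alpha\beta}|\les|D_gU||U|+|\partial g||U|^2 .
\end{equation}
The flux of $T^{\alpha0}$ through a hypersurface with conormal close to $dt$ is comparable to $|U|^2$. Therefore
$$[U]_g^2\les\|U(0)\|_{L^2}^2+\|\Theta\|_\cL[U]_g^2+\|F\|_\cN[U]_g,$$
which gives (i). Using the level sets of $\Phi^0$, we also get $\|V\circ\Phi^{-1}\|_{L^\infty L^2}\les[V]_h$ for every $(h,V)$. Thus $\|\theta(\Phi^0)\|_\cM\les\|\theta\|_{L^2(0,1)}$ for every function $\theta$. Testing $F$ against $\theta(\Phi^0)$ gives (ii).
\end{proof}

\section{Lifting of the solution}

\subsection{The family of surfaces and its gauge}

Fix $f\in\cD_0$. Let $u^\lambda$ solve \eqref{eq:graph} with datum $P_{\le\lambda}f$ and $u^\lambda(0)\in L^2$. It vanishes for small $\lambda$, and its datum is $f$ for large $\lambda$. Suppose that the $u^\lambda$ exist on $\Omega$ for $\lambda\le\Lambda$. A dot denotes $\lambda\partial_\lambda$. We put
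$$
v=\dot u^\lambda,\qquad E_\lambda=\|\partial v(0)\|_{L^2}\les\|1_{\lambda\le|D|\le2\lambda}f\|_{L^2},\qquad c_\lambda=\varpi(\lambda)E_\lambda,
$$
so that
\begin{equation}\label{eq:c}
\int_0^\Lambda c_\lambda\frac{d\lambda}\lambda\les\ve^2 .
\end{equation}

Define $\chi_\lambda(t)=1-(1-\chi(\lambda t))(1-\chi(\lambda(1-t)))$. Through the graph parametrization, the tangential part $(0,v)^\top$ is a regular vector field on $\Omega$. Let $\Phi=\Phi^\lambda$ solve
$$
\dot\Phi=-\big((1-\chi_\lambda)(0,v)^\top\big)\circ\Phi,\qquad\Phi=\mathrm{id}\ \text{ for small }\lambda .
$$
It is a diffeomorphism of $\Omega$, equal to the identity near $\partial\Omega$. Our parametrization is $X=\iota\Phi+(0,u^\lambda\circ\Phi)$. It satisfies
\begin{equation}\label{eq:gauge}
\dot X=\psi+Y,\qquad\psi=(0,v)^\perp,\qquad Y=\chi_\lambda(\Phi^0)\,(0,v)^\top .
\end{equation}
So the points move normally, except in two boundary layers of thickness $O(1/\lambda)$. We choose the orthonormal normal frame $(N_i)$ to be constant for small $\lambda$ and to satisfy $(\dot N_i)^\perp=0$.

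From now on, tensors are identified with their components in the frames $(\partial_\alpha X)$ and $(N_i)$. Norms, dots and Fourier multipliers act on these functions on $\Omega$. Let $\omega=(\eta(\partial_\alpha N_i,N_j))$, and let $\Gamma$ denote the collection of $\omega$ and the Christoffel symbols. The standard variation formulas are
\begin{equation}\label{eq:var}
\begin{gathered}
\dot g_{\alpha\beta}=-2\eta(\psi,A_{\alpha\beta})+\nabla_\alpha Y_\beta+\nabla_\beta Y_\alpha,\qquad
\dot\omega=A*\nabla\psi+A*A*Y,\\
\dot\Gamma=A*\nabla\psi+\nabla A*\psi+\nabla^2Y+A*A*Y .
\end{gathered}
\end{equation}
The formula for $\dot\omega$ is the Ricci equation in the directions $(\lambda\partial_\lambda,\partial_\alpha)$. Outside the layers, $\dot\Gamma$ is quadratic, which is the reason for this choice of gauge. For $B_k=(\nabla^kA)\dot{}$ we have
\begin{equation}\label{eq:B}
B_k=\nabla^{k+2}\psi+\sum_{a+b+c=k}\nabla^aA*\nabla^bA*\nabla^c\psi+Y*\nabla^{k+1}A+\nabla Y*\nabla^kA .
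\end{equation}
Indeed, the variation is linear in $\dot X$. The tangential part contributes the Lie derivative of $\nabla^kA$, which gives the last two terms. For the normal part, start from $\dot A=\nabla^2\psi+A*A*\psi$ and use $B_{k+1}=\nabla B_k+\dot\Gamma*\nabla^kA$.

\subsection{The bootstrap assumption}

We measure functions at the scale $1/\lambda$ by
$$\|F\|_\lambda=\varpi(\lambda)\|F\|_\cE+\lambda^{1/2}\|F\|_\cM+\|F\|_{L^\infty}.$$
Consider the continuous function
$$
\beta(\lambda)=\sum_{k=0}^K\lambda^{-k-1}\|B_k\|_\lambda+\lambda^{-1}\|\dot\omega\|_\lambda+\lambda^{-1}\|\dot\Gamma\|_{L^\infty}+\|\dot\Gamma\|_\cL+\|\partial\dot X\|_{L^\infty}.
$$
Throughout the next section we take $\lambda\le\Lambda$ and assume
\begin{equation}\label{eq:H}
\int_0^\Lambda\beta(\mu)\frac{d\mu}\mu\le\ve .
\end{equation}
No constant will depend on $\lambda$, $\Lambda$ or $\ve$.

\section{Properties of the lifted solution}

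\subsection{Connection and curvature}

Integrating in the parameter, we obtain from \eqref{eq:H}
\begin{gather}
|\partial X-\iota|\le\ve,\qquad\|\Gamma\|_\cL\le\ve,\qquad|\Gamma|\le\ve\lambda,\qquad\|\Gamma\|_\cM\le\ve\lambda^{1/2},\label{eq:Gam}\\
\lambda^{1/2}\|\nabla^kA\|_\cM+\|\nabla^kA\|_{L^\infty}\les\ve\lambda^{k+1},\qquad0\le k\le K .\label{eq:A1}
\end{gather}
The last bound in \eqref{eq:Gam} uses $\|\Gamma\|_\cM^2\le\|\Gamma\|_{L^\infty}\|\Gamma\|_\cL$. The first implies $|d\Phi-I|+|\partial u^\lambda|\les\ve$, and that $g$ is admissible.

View $\nabla^k\mathsf T$ as a family of one-forms in its outermost index. Since $|\partial g|\les|\Gamma|$, \eqref{eq:comm} and Lemma \ref{energy} give, for $\mathsf T=A$ or a regular Jacobi field and $1\le k\le2K$,
\begin{equation}\label{eq:en}
[\nabla^k\mathsf T]_g\les\|\nabla^k\mathsf T(0)\|_{L^2}+\sum_{a+b+c=k-1}\big\|\,|\nabla^aA||\nabla^bA||\nabla^c\mathsf T|\,\big\|_\cN .
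\end{equation}
For any regular tensor we also have
\begin{equation}\label{eq:sob}
\|\mathsf T\|_{L^\infty}\les\lambda^{n/2}\sum_{j=0}^n\lambda^{-j}\|\nabla^j\mathsf T\|_{L^\infty L^2}.
\end{equation}
To see this, rescale to $\lambda=1$, so that $|\partial\mathsf T|\les|\nabla\mathsf T|+|\mathsf T|$. Then apply $n$ times the embedding $W^{1,q}\subset L^{q'}$ with $1/q-1/q'=1/(2n)$.

\begin{lemma}\label{highA}
For $n\le k\le2K$, $\|\nabla^kA\|_\cE\les\ve\lambda^{k+1}/\varpi(\lambda)$. Moreover $|\nabla^{K+1}A|\les\ve\lambda^{K+2}$.
\end{lemma}

\begin{proof}
For $k\le K$ this follows from \eqref{eq:H}, because $\mu^{k+1}/\varpi(\mu)$ is increasing. For $k>K$ we use \eqref{eq:en} and induction. Near $t=0$ our coordinates are those of the graph. Eliminating time derivatives by \eqref{eq:graph} and using the Gagliardo--Nirenberg inequalities, we find
$$\|\nabla^kA(0)\|_{L^2}\les\|\partial_x^{k+1}P_{\le\lambda}f\|_{L^2}\les\ve^2\lambda^{k+1}/\varpi(\lambda).$$
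In the cubic terms we may assume $a\le b\le c$. Then $b\le K$ and $n\le c<k$, and
$$\|\nabla^aA\|_\cM\|\nabla^bA\|_\cM\|\nabla^cA\|_\cE\les\ve^3\lambda^{k+1}/\varpi(\lambda).$$
The pointwise bound follows from \eqref{eq:sob}.
\end{proof}

\subsection{Jacobi fields}

\begin{lemma}\label{jac}
Let $\psi$ be any regular Jacobi field on the surface of parameter $\lambda$, and let $E=\|\nabla\psi(0)\|_{L^2}$. Set
$$
\mathsf Z=\sup_{\nu>0}\Big(\nu\|P_{>\nu}\psi\|_\cE+\frac{\nu^{3/2}}{\varpi(\nu)}\|P_{\le\nu}\psi\|_\cM+\frac{\nu}{\varpi(\nu)}\|P_{\le\nu}\psi\|_{L^\infty}\Big).
$$
Then $[\nabla\psi]_g+\mathsf Z\les E$ and, for $a,b\le K$,
\begin{equation}\label{eq:hardy}
\big\|\,|\nabla^bA||\psi|\,\big\|_\cE\les\ve\lambda^b\mathsf Z,\qquad
\big\|\,|\nabla^aA||\nabla^bA||\psi|\,\big\|_\cN\les\ve^2\lambda^{a+b}\mathsf Z .
\end{equation}
\end{lemma}

\begin{proof}
Since $\psi$ is regular, $\mathsf Z$ is finite. Splitting $\psi=P_{>\mu}\psi+P_{\le\mu}\psi$, we get for any function $B$
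\begin{equation}\label{eq:prod}
\|B\psi\|_\cE+\mu^{1/2}\|B\psi\|_{L^2}\les\mu^{-1}\|B\|_\mu\,\mathsf Z .
\end{equation}
Write $\nabla^bA=\int_0^\lambda B_b^\mu\,d\mu/\mu$, and similarly for $\nabla^aA$ and $\omega$. Then \eqref{eq:prod} gives the first bound in \eqref{eq:hardy}, and also $\|\omega\psi\|_\cE\les\ve\mathsf Z$. In the product $B_a^\mu B_b^{\mu'}\psi$, put the factor with the smaller parameter in $\cM$ and the product of the other two in $L^2$. The second norm in \eqref{eq:hardy} is then at most a constant times
$$
\lambda^{a+b}\mathsf Z\iint_{\mu'\le\mu\le\lambda}\Big(\frac{\mu'}\mu\Big)^{1/2}\beta(\mu')\beta(\mu)\frac{d\mu'}{\mu'}\frac{d\mu}\mu\le\ve^2\lambda^{a+b}\mathsf Z .
$$
This proves \eqref{eq:hardy}. By \eqref{eq:en} with $k=1$, we now have $[\nabla\psi]_g\les E+\ve^2\mathsf Z$.

It remains to show that $\mathsf Z\les\mathsf N$, where $\mathsf N=[\nabla\psi]_g+\ve\mathsf Z$. Since $\partial\psi=\nabla\psi+\omega*\psi$, we have $\|\partial\psi\|_\cE\les\mathsf N$. By \eqref{eq:LP} and Bernstein's inequality, this controls the first and third terms of $\mathsf Z$. For the second, let $\nu'=\min(\nu,\lambda)$ and write
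$$
\omega\psi=\omega^{\nu'}P_{\le\nu}\psi+\Big(\omega^{\nu'}P_{>\nu}\psi+\int_{\nu'}^\lambda\dot\omega^\mu\psi\,\frac{d\mu}\mu\Big).
$$
By \eqref{eq:Gam}, the first term is $O(\ve\nu^{-1/2}\varpi(\nu)\mathsf Z)$ in $\cM$. By \eqref{eq:Gam} and \eqref{eq:prod}, the bracket is $O(\ve\nu^{-1/2}\mathsf Z)$ in $L^2$. Moreover $\|P_\nu F\|_\cM\les\nu^{n/2}\|F\|_{L^2}$ by Bernstein's inequality. Together with \eqref{eq:str}, this gives
$$
\|P_\nu\psi\|_\cM\les\nu^{-1}\big(\|P_\nu\nabla\psi\|_\cM+\|P_\nu(\omega\psi)\|_\cM\big)\les\nu^{-3/2}\varpi(\nu)\mathsf N .
$$
As $n>3$, we can sum this over the frequencies $2^{-j}\nu$, $j\ge0$.
\end{proof}

We return to the Jacobi field of \eqref{eq:gauge}, whose datum has frequency comparable to $\lambda$.

\begin{lemma}\label{psi}
For $1\le k\le K+2$ and $0\le b\le K+1$,
$$
\|\nabla^k\psi\|_\lambda\les\lambda^{k-1}c_\lambda,\qquad
\lambda^{1/2}\|\psi\|_\cM+\|\psi\|_{L^\infty}\les\lambda^{-1}c_\lambda,\qquad
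\big\|\,|\nabla^bA||\psi|\,\big\|_\lambda\les\lambda^bc_\lambda .
$$
\end{lemma}

\begin{proof}
At $t=0$, Bernstein's inequality, \eqref{eq:graph} and its linearization give $|\partial^{j+1}u^\lambda|\les\lambda^j$ and $\|\partial^jv\|_{L^2}\les\lambda^{j-1}E_\lambda$ for $j\ge0$. Hence $\|\nabla^k\psi(0)\|_{L^2}\les\lambda^{k-1}E_\lambda$, and $\mathsf Z\les E_\lambda$ by Lemma \ref{jac}. We shall prove
\begin{equation}\label{eq:ind}
[\nabla^k\psi]_g\les\lambda^{k-1}E_\lambda,\qquad1\le k\le K+2+2n .
\end{equation}

First we check that \eqref{eq:ind} at the orders $k,\dots,k+2n$ implies $\|\nabla^k\psi\|_\lambda\les\lambda^{k-1}c_\lambda$. The bound in $\cE$ is clear, and \eqref{eq:sob} gives $|\nabla^{k+j}\psi|\les\lambda^{k+j-1}c_\lambda$ for $0\le j\le n$. In $\cM$, the part $P_{\le\lambda}\nabla^k\psi$ is controlled by \eqref{eq:str}. For $\nu>\lambda$, we use $n$ times \eqref{eq:LP} and $\partial=\nabla+\Gamma*$, and then \eqref{eq:str} and \eqref{eq:Gam}:
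\begin{align*}
\|P_\nu\nabla^k\psi\|_\cM&\les\nu^{-n}\|P_\nu\nabla^{k+n}\psi\|_\cM+\sum_{j<n}\nu^{-j-1}\|\Gamma\|_\cM\|\nabla^{k+j}\psi\|_{L^\infty}\\
&\les(\lambda/\nu)\,\lambda^{k-3/2}c_\lambda .
\end{align*}
This is summable over $\nu=2^j\lambda$, $j\ge1$.

The case $k=1$ implies the second bound of the lemma. Indeed, $P_{\le\lambda}\psi$ is controlled by $\mathsf Z$, while $\|P_{>\lambda}\psi\|\les\lambda^{-1}\|\nabla\psi\|+\ve\|\psi\|$ both in $\cM$ and in $L^\infty$.

Now we prove \eqref{eq:ind} by induction, using \eqref{eq:en} with $a\le b$. If $b\le K$ and $c=0$, we apply \eqref{eq:hardy}. If $b\le K$ and $c\ge1$, then
$$\|\nabla^aA\|_\cM\|\nabla^bA\|_\cM\|\nabla^c\psi\|_\cE\les\ve^2\lambda^{k-1}E_\lambda .$$
If $b>K$, then $b\le2K$, $a+c\le2n$ and $k-1>4n$. So the induction hypothesis and the two preceding paragraphs already give $\|\nabla^c\psi\|_\cM\les\lambda^{c-3/2}c_\lambda$. With Lemma \ref{highA},
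$$\|\nabla^aA\|_\cM\|\nabla^bA\|_\cE\|\nabla^c\psi\|_\cM\les\ve^2\lambda^{k-1}E_\lambda .$$
This proves \eqref{eq:ind}, and hence the first two bounds.

For the third, the $\cM$ and $L^\infty$ parts follow from $|\nabla^bA|\les\lambda^{b+1}$. The $\cE$ part follows from \eqref{eq:hardy} if $b\le K$, and from Lemma \ref{highA} and $|\psi|\les\lambda^{-1}c_\lambda$ if $b=K+1$.
\end{proof}

\subsection{Proof of Proposition \ref{small}}

Let $\mathsf F$ be a tensor which is, at each point, a fixed smooth function of the tangent plane. Then $\nabla\mathsf F=\mathsf F'*A$ with $\mathsf F'$ of the same kind, so
\begin{equation}\label{eq:F}
|\nabla^j\mathsf F|\les\sum_{b<j}\lambda^{j-1-b}|\nabla^bA|\les\lambda^j,\qquad1\le j\le K+1 .
\end{equation}
This applies to the linear maps $\psi\mapsto v$ and $\psi\mapsto(0,v)^\top$, to $d\Phi^0$, and to the coordinate vector fields of the graph parametrization. In particular,
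$$|\nabla^jY|\les1_{I}(x^0)\sum_{i\le j}\lambda^{j-i}|\nabla^i\psi|,\qquad j\le2,$$
where $I\subset[0,1]$ has measure $O(1/\lambda)$.

By \eqref{eq:B}, for $k\le K$,
$$
|B_k|\les\sum_{c=1}^{k+2}\lambda^{k+2-c}|\nabla^c\psi|+\sum_{b=0}^{k+1}\lambda^{k+1-b}|\nabla^bA||\psi|,
$$
and $\dot\omega$ obeys the same bound as $B_0$. Lemma \ref{psi} gives $\|B_k\|_\lambda\les\lambda^{k+1}c_\lambda$ and $\|\dot\omega\|_\lambda\les\lambda c_\lambda$. By \eqref{eq:gauge} and \eqref{eq:var}, it also gives $|\partial\dot X|\les c_\lambda$, $|\dot\Gamma|\les\lambda c_\lambda$ and
$$
\|\dot\Gamma\|_\cL\les\|A\|_\cM\|\nabla\psi\|_\cM+\|\nabla A\|_\cM\|\psi\|_\cM+|I|\lambda c_\lambda\les c_\lambda .
$$
Thus $\beta(\lambda)\les c_\lambda$. By \eqref{eq:c}, the assumption \eqref{eq:H} holds with $C\ve^2\le\ve/2$ in place of $\ve$.

Next we go back to the graph coordinates. By \eqref{eq:F}, for $k\le K$,
$$
|\partial^{k+1}v|\circ\Phi\les\sum_{c=1}^{k+1}\lambda^{k+1-c}|\nabla^c\psi|+\sum_{b=0}^k\lambda^{k-b}|\nabla^bA||\psi| .
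$$
Lemmas \ref{energy}(ii) and \ref{psi} yield
\begin{equation}\label{eq:v}
\|\partial^{k+1}v\|_{L^\infty L^2}\les\lambda^kE_\lambda .
\end{equation}

Let $\Lambda_*>0$ be the supremum of the $\Lambda$ for which the family exists and \eqref{eq:H} holds. Suppose $\Lambda_*<\infty$. For $\lambda<\Lambda_*$, we have $|\partial u^\lambda|\les\ve$, and $\partial u^\lambda$ is bounded in $L^\infty H^K$ by \eqref{eq:v}. By the classical theory, $u^{\Lambda_*}$ exists on $\Omega$, and so does $u^\lambda$ for $\lambda$ near $\Lambda_*$. Since \eqref{eq:H} has been improved, it persists beyond $\Lambda_*$, a contradiction. So $\Lambda_*=\infty$, and \eqref{eq:dyad} follows by integrating \eqref{eq:v}.

Finally, let $u_\theta$ have datum $f_\theta=(1-\theta)f+\theta f'\in\cD_0$. Put $\tilde v=\partial_\theta u_\theta$ and $\tilde\psi=(0,\tilde v)^\perp$. Apply Lemma \ref{jac} in the gauge attached to $f_\theta$, with $\lambda$ so large that $P_{\le\lambda}f_\theta=f_\theta$. As above,
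\begin{align*}
\|\partial\tilde v\|_{L^\infty L^2}&\les\|\nabla\tilde\psi\|_\cE+\big\|\,|A||\tilde\psi|\,\big\|_\cE\les\|\nabla\tilde\psi(0)\|_{L^2}\\
&\les\|\partial\tilde v(0)\|_{L^2}+\|\partial_xf_\theta\|_{L^n}\|\tilde v(0)\|_{L^{2n/(n-2)}}\les\|f-f'\|_{L^2}.
\end{align*}
Integration in $\theta$ gives \eqref{eq:lip}. \qed

\section{Proof of the theorems}

\subsection{Small rough data}\label{sec:rough}

By \eqref{eq:lip} and truncation in frequency, $S$ extends to all data $f\in L^2$ with $\|f\|_\cB<\ve^2$, and \eqref{eq:lip}, \eqref{eq:dyad} remain true. By \eqref{eq:dyad},
$$
\|P_\nu(SP_{\le2\lambda}f-SP_{\le\lambda}f)\|_{L^\infty L^2}\les\min\big(1,(\lambda/\nu)^K\big)\|1_{\lambda\le|D|\le4\lambda}f\|_{L^2}.
$$
Let $\mathcal X$ be $\dot B^{n/2}_{2,1}$, or $\dot H^{s'}$ with $0<s'<K$. Summing over dyadic $\lambda$ by Schur's test, we obtain
$$
\|Sf\|_{L^\infty\mathcal X}\les\|f\|_{\mathcal X},\qquad
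\|Sf-SP_{\le\lambda}f\|_{L^\infty\mathcal X}\les\|1_{|D|\ge\lambda}f\|_{\mathcal X}.
$$
For fixed $\lambda$, the map $f\mapsto SP_{\le\lambda}f$ is Lipschitz in $L^2$ and locally bounded in $L^\infty H^K$. By interpolation, it is continuous into $C([0,1];L^2\cap\mathcal X)$. As $\lambda\to\infty$, these maps converge to $S$ uniformly on compact subsets of $L^2\cap\mathcal X$. So $S$ is continuous from $L^2\cap\mathcal X$ to $C([0,1];L^2\cap\mathcal X)$.

Convergence in $\dot B^{n/2}_{2,1}$ implies uniform convergence, so \eqref{eq:ext} passes to the limit. If $f\in H^\infty$, then $Sf\in C([0,1];H^{K-1})$. It is therefore the classical solution, and it is smooth.

\begin{proof}[Proof of Theorem \ref{global}]
Take $\delta=0$, $K=4n$, $\iota(t,x)=(t,x,0)$ and $\ve_*=\ve^2$. Then $\cB=\dot B^{n/2}_{2,1}$. This norm and the estimates \eqref{eq:lip}, \eqref{eq:dyad} are invariant under $u\mapsto r^{-1}u(rt,rx)$, $r\in2^{\mathbb Z}$. So Proposition \ref{small} holds on every interval $[0,r]$ with the same constants, and hence on $[0,\infty)$. The above argument then applies on $[0,\infty)$.
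\end{proof}

\subsection{Large data}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\delta\in(0,1/2)$ with $s_0=n/2+2\delta\le s$, and $K>s+1$. Then $H^{s_0}\subset\cB$. Fix $f^*\in\cD$, a small $r>0$, and the points $x_j=rj$, $j\in\mathbb Z^n$. Let $\chi_1(y)=\chi(y/3n)$ and $\chi_2(y)=\chi(y/7n)$. For a datum $f$, write
$$F_j(y)=f(x_j+ry)-f^*(x_j)=(w_1,\nabla w_0),$$
where $w_0$ has mean zero on $\{|y|\le6n\}$, and put $f_j=(\chi_1w_1,\nabla(\chi_1w_0))$. This datum is linear in $F_j$, and Poincar\'e's inequality gives $\|f_j\|_{H^{s'}}\les\|\chi_2F_j\|_{H^{s'}}$ for $s'\ge0$. If $f=f^*$, then $F_j(0)=0$. Since $0<s_0-n/2<1$, the Sobolev--Morrey embedding then gives
$$\|f_j\|_{H^{s_0}}\les\|F_j\|_{\dot H^{s_0}}\le r^{2\delta}R .$$

The graph of the linear function with gradient $f^*(x_j)$ is a time-like plane. A linear change of $(t,x)$ preserving the time slices turns its metric into the Minkowski metric. These changes, and the resulting embeddings $\iota$, lie in compact sets determined by $R$ and $\gamma$. We can therefore fix $r$, depending only on $n,m,s,R,\gamma$, so that Section \ref{sec:rough} applies to every $f_j$ for all $f$ in an $H^s$ neighborhood of $f^*$.

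Add back the linear function and undo the changes of variables. We obtain $T\in(0,r]$, with the same dependence as $r$, and uniformly time-like solutions $u^j$ on $[0,T]\times\R^n$. They satisfy $\partial u^j(0)=f$ on $B(x_j,3nr)$ and
$$\|\partial u^j-f^*(x_j)\|_{L^\infty H^{s'}}\le C_r\|\chi_2F_j\|_{H^{s'}},\qquad0\le s'<K .$$

Causal curves of a time-like surface have speed at most one. For smooth $f$, uniqueness in backward cones shows that the $\partial u^j$ agree on the overlaps of the cylinders $[0,T]\times B(x_j,2nr)$. The same follows for rough $f$ by continuity. So they define a solution, and $\partial u=\sum_j\varphi((x-x_j)/r)\,\partial u^j$ for a partition of unity with $\varphi$ supported in $B(0,n)$. By the localization property of Sobolev norms,
$$
\|\partial u\|_{L^\infty H^{s'}}^2\le C_r\sum_j\big(\|\chi_2f(x_j+r\,\cdot)\|_{H^{s'}}^2+|f^*(x_j)|^2\big)\le C_r\big(\|f\|_{H^{s'}}^2+R^2\big).
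$$
For $s'=s$, the tails of this sum are uniformly small when $f$ ranges over a compact set. Hence $\partial u$ belongs to $C([0,T];H^s)$ and depends continuously on $f$. The same summation applied to \eqref{eq:lip} gives the Lipschitz bound. Regularity of order $s'<K$ is preserved by the last estimate, and higher regularity by the classical theory. Since smooth data are dense, the maps constructed near different $f^*$ coincide where both are defined, and the extension is unique.
\end{proof}

\section{Optimality of the exponent}\label{sec:opt}

We close with the example of a rotating plane. Take $m=1$; for larger $m$, add zero components. The function $u=x_1\tan(t+\pi/3)$ solves \eqref{eq:graph}, and is time-like where $|x_1|<\cos(t+\pi/3)$. With $x_1=\sin\alpha\,\cos(t+\pi/3)$ and $x'=(x_2,\dots,x_n)$, its metric is
$$\cos^2\alpha\,(-dt^2+d\alpha^2)+|dx'|^2 .$$
So, for $t<\pi/6$, the causal past of $(t,0)$ meets the initial slice inside $Q=\{|x_1|\le1/4,\ |x'|\le1\}$.

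Cut off $u_1=4x_1$ to a compact neighborhood of $Q$ in $\{|x_1|<1/2\}$. Cut off $u_0=\sqrt3\,x_1$ outside a neighborhood of the support of $u_1$. Then $u_1^2<1+|\nabla u_0|^2$ everywhere, so we have a uniformly time-like datum $f\in C_c^\infty$. By uniqueness in the causal past, its smooth solution satisfies $\partial_1u(t,0)=\tan(t+\pi/3)$ and cannot exist up to $t=\pi/6$.

The data $f(x/r)$, $0<r\le1$, have the same value of $\gamma$, are bounded in $H^s$ for $0\le s\le n/2$, and have lifespan at most $\pi r/6$. Thus Theorem \ref{main} fails for these $s$.

\begin{remark}
The method does not extend as it stands to $n\le3$. The sign in \eqref{eq:bilap} below requires $n+2\delta>4$.
\end{remark}

\section{Appendix A}

Here we construct approximately conserved densities for Proposition \ref{bil}. In both appendices, $c_0$ and $C_0$ denote positive constants depending only on $n$ and $\delta$. Implicit constants may also depend on $\kappa$ and on the symbols involved, but never on $\mu$. We identify $g$ with the matrix $(g^{\alpha\beta})$, and $*$ now denotes convolution in $x$.

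Normalize $[U]_g=[V]_h=1$. Let $\mu\ge1/\kappa$, and put
$$\ell=(\kappa\mu)^{-1}\le1,\qquad\cK(y)=\ell^{-n}(1+|y|/\ell)^{-n-10}.$$
The letters $e=e(t,x)$ and $\ee=\ee(t)$ stand for nonnegative functions, changing from line to line, with $\int_\Omega e\les1$ and $\int_0^1\ee\les1$. By the definition of $[U]_g$, a product of translates of the form $|D_gU||U|$ or $|\partial g||U||U|$ is an $e$. So is any average of such products against a measure of bounded mass that is independent of $(t,x)$.

\subsection*{Freezing the metric}

Let $\mathsf q$ be a kernel with $|\mathsf q|+\mu^{-1}|\nabla\mathsf q|\les\cK$. Fix $(t,x)$, and let $G$ be the constant matrix $g(t,x)$. With $x'=x+y+y'$, we have at time $t$
\begin{multline}\label{eq:freeze}
|\mathsf q*D_GU|(x+y)\les\int\cK(y')\Big\{\big(|D_gU|+|\partial g||U|\big)(x')\\
+\mu|x'-x|\,|U(x')|\int_0^1|\partial g|\big(x+\theta(x'-x)\big)d\theta\Big\}dy' .
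\end{multline}
Indeed, $D_GU-D_gU=((G-g)^{\alpha\beta}\partial_\alpha U_\beta,0)$. Also $\partial_tU=C^j(g)\partial_jU+O(|D_gU|)$, with smooth matrices $C^j$. Substitute this and integrate by parts in the convolution to get \eqref{eq:freeze}.

\subsection*{Half waves}

For constant $G$ with $|G-\eta^{-1}|\le\kappa$, let $H(G,\xi)>0$ and $-\tilde H(G,\xi)=-H(G,-\xi)$ be the roots of
$$G^{00}H^2-2G^{0j}\xi_jH+G^{jk}\xi_j\xi_k=0 .$$
Set
\begin{equation}\label{eq:pot}
\phi=\Delta^{-1}\partial_jU_j,\qquad R_\alpha=U_\alpha-\partial_\alpha\phi=\Delta^{-1}\partial_j(\partial_jU_\alpha-\partial_\alpha U_j).
\end{equation}
These will only be used away from frequency zero. With $H,\tilde H$ acting as multipliers, $\mathsf z=U_0-i\tilde H\phi$ satisfies
$$
(\partial_t+iH)\mathsf z=\partial_tU_0+\frac{2G^{0j}\partial_jU_0+G^{jk}\partial_j(U_k-R_k)}{G^{00}}+i\tilde HR_0 .
$$
The right side is a multiplier of order zero applied to $D_GU$. Since $\bar{\mathsf z}=U_0+iH\phi$,
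$$
U_0=2\,\mathrm{Re}\,\frac H{H+\tilde H}\mathsf z,\qquad U_j=-2\,\mathrm{Re}\,\frac{D_j}{H+\tilde H}\mathsf z+R_j .
$$
Use a partition of unity of $\{1/2\le|\xi|\le2\}$. Up to the terms $P_\mu R_j$, each component of $P_\mu U$ is then a finite sum of real parts of functions
$$z_G=\sigma(G,D/\mu)\,\mathsf z,$$
where $\sigma$ is smooth and supported in a ball $|\xi-\xi_0|\le\kappa$, with $1/2\le|\xi_0|\le2$.

\subsection*{Densities and fluxes}

Fix one such piece. For a smooth symbol $b(G,\xi,\xi')$, defined for $|\xi-\xi_0|,|\xi'-\xi_0|\le2\kappa$, set
\begin{gather*}
\rho[b](t,x)=\iint b\Big(G,\frac\xi\mu,\frac{\xi'}\mu\Big)\hat z_G(t,\xi)\overline{\hat z_G(t,\xi')}\,e^{ix\cdot(\xi-\xi')}\frac{d\xi\,d\xi'}{(2\pi)^{2n}}\bigg|_{G=g(t,x)},\\
\|b\|=\max_{|\gamma|\le4n+40}\kappa^{|\gamma|}\sup|\partial_{\xi,\xi'}^\gamma b| .
\end{gather*}
In particular $\rho=\rho[1]=|z|^2$, where $z(t,x)=z_{g(t,x)}(t,x)$. Define
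$$
\zeta=\xi-\xi',\quad v_0=\frac{\xi_0}{|\xi_0|},\quad L_0=\partial_t+v_0\cdot\nabla,\quad
\mathbf V=\int_0^1\nabla_\xi H(G,\xi'+\theta\zeta)\,d\theta-v_0 .
$$

\begin{lemma}\label{dens}
We have $\|\rho[b]\|_{L^\infty L^1}\les1$ and
\begin{gather}
\partial_j\rho[b]=i\mu\,\rho[\zeta_jb]+O(e),\qquad L_0\rho[b]+\partial_j\rho[\mathbf V^jb]=O(e),\label{eq:flux}\\
|\rho[b]|\le C_0\|b\|\,\cK*\rho+\mu^{-1}e .\label{eq:dom}
\end{gather}
\end{lemma}

\begin{proof}
Multiply $b$ by $\chi((\xi-\xi_0)/\kappa)\chi((\xi'-\xi_0)/\kappa)$, which does not change $\rho[b]$. Then $\rho[b]$ is the integral of $z_G(x+y)\overline{z_G(x+y')}$ against a kernel bounded by $C_0\|b\|\cK(y)\cK(y')$. Moreover $|z_G|+|\partial_Gz_G|\les\cK*|U|$. This gives the $L^\infty L^1$ bound. It also shows that a derivative falling on $G=g(t,x)$ contributes $O(e)$.

For frozen $G$, the first identity in \eqref{eq:flux} is exact. Because $H(\xi)-H(\xi')=\zeta\cdot(\mathbf V+v_0)$, the second is exact up to the terms in which one factor $z_G$ is replaced by $(\partial_t+iH)z_G=\mathsf q*D_GU$. These terms are $O(e)$ by \eqref{eq:freeze}.

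Finally, $|\rho[b](x)|\le C_0\|b\|\int\cK(y)|z_{g(x)}(x+y)|^2dy$, and
$$
|z_{g(x)}(x+y)|^2-\rho(x+y)\les(\cK*|U|)^2(x+y)\,|y|\int_0^1|\partial g|(x+\theta y)\,d\theta .
$$
Since $\int|y|\cK\les\mu^{-1}$, this proves \eqref{eq:dom}.
\end{proof}

Take $G=g(t,x)$ in the decomposition of $P_\mu U$, and use $|P_\mu U|^2\les\cK*|P_\mu U|^2$. Summing over the pieces, we get
\begin{equation}\label{eq:recover}
|P_\mu U|^2\les\sum\cK*\rho+\rho_*,\qquad\rho_*=\sum_j\cK*|P_\mu R_j|^2 .
\end{equation}
By \eqref{eq:pot}, $|P_\mu R_j|$ is bounded by a constant times both $\cK*|U|$ and $\mu^{-1}\cK*|D_gU|$. Hence
\begin{equation}\label{eq:rem}
\rho_*\le\mu^{n-1}\ee,\qquad\|\rho_*\|_{L^\infty L^1}\les1 .
\end{equation}

\section{Appendix B}

We now prove Proposition \ref{bil}. The point is that, for a suitable weight $a$, the function $a*\rho$ is strictly convex in space-time, up to errors that are integrable in time.

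\subsection*{The weight}

Let $p=1+2\delta\in[1,2)$, and put
$$r(y)=(\ell^2+|y|^2)^{1/2},\qquad a=\chi r^p,\qquad w=\mu^{-2}r^{p-4}*\rho .$$
Subscripts on $a$ denote derivatives. We have $|\partial^ja|\les\mu^{j-1}$ for $1\le j\le4$, $|\partial^4a|\le C_0r^{p-4}$, and $\cK*r^{p-4}\le C_0r^{p-4}$. Also $\cK*\cK\les\cK\les\mu^{n+p-4}r^{p-4}$. With \eqref{eq:dom}, these give
\begin{equation}\label{eq:w}
w\les\mu,\qquad\cK*\rho\les\mu^{n-1+2\delta}w,\qquad\mu^{-2}r^{p-4}*|\rho[b]|\le C_0\|b\|w+\ee .
\end{equation}

Let $\pi=I-v_0\otimes v_0$, and let $\Delta'=\pi^{jk}\partial_j\partial_k$ be the Laplacian in the $n-1$ directions orthogonal to $v_0$. Put $\tau^2=\ell^2+(v_0\cdot y)^2$. Applying twice the formula
$$\Delta'r^q=q(n+q-3)r^{q-2}+q(2-q)\tau^2r^{q-4},$$
we find
\begin{multline}\label{eq:bilap}
-\Delta'^2r^p=p(2-p)r^{p-4}\Big[(n+p-3)(n+p-5)\\
+2(4-p)(n+p-5)\frac{\tau^2}{r^2}+(4-p)(6-p)\frac{\tau^4}{r^4}\Big].
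\end{multline}
Our condition on $\delta$ says precisely that $n+p>5$. Since $p\ge1$, the Hessian of $r^p$ is at least $\ell^2r^{p-4}I$. Therefore, on all of $\R^n$,
\begin{equation}\label{eq:a}
(a_{jk})\ge(\ell^2r^{p-4}-C_0)I,\qquad-\Delta'^2a\ge c_0r^{p-4}-C_0 .
\end{equation}

\subsection*{Convexity}

Let $J^j=\rho[\mathbf V^j]$, $\Pi^{jk}=\rho[\mathbf V^j\mathbf V^k]$ and $L_j=\partial_j$. In the constant frame $(L_\alpha)$, define a real one-form $Z$ and a symmetric form $\cH$ by
\begin{gather*}
Z_0=-a_j*J^j,\qquad Z_j=a_j*\rho,\\
\cH_{00}=a_{jk}*\Pi^{jk},\qquad\cH_{0j}=-a_{jk}*J^k,\qquad\cH_{jk}=a_{jk}*\rho .
\end{gather*}
Lemma \ref{dens} gives
\begin{equation}\label{eq:Z}
|Z|\les1,\qquad L_\alpha Z_\beta=\cH_{\alpha\beta}+O(\ee).
\end{equation}

\begin{lemma}\label{convex}
If $\kappa$ is small enough, then $\cH\ge(c_0w-\ee)I$ and $\int_\Omega\rho\,w\les1$.
\end{lemma}

\begin{proof}
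Let $\mathbf v=\nabla_\xi H(G,\xi)-v_0$ and $\mathbf v'=\nabla_\xi H(G,\xi')-v_0$. Since $H(\eta^{-1},\xi)=|\xi|$, the symbols $\mathbf v,\mathbf v',\mathbf V$ have norm at most $C_0\kappa$. Taylor's formula gives
$$
\mathbf V=\tfrac12(\mathbf v+\mathbf v')+\zeta_i\zeta_l\,b_1^{il},\qquad\mathbf v-\mathbf v'=\big(|\xi_0|^{-1}\pi+b_2\big)\zeta,
$$
with $\|b_1\|\le C_0$ and $\|b_2\|\le C_0\kappa$. Hence
$$
\mathbf V^j\mathbf V^k=\tfrac12(\mathbf v^j\mathbf v'^k+\mathbf v^k\mathbf v'^j)+\frac{(\pi\zeta)^j(\pi\zeta)^k}{4|\xi_0|^2}+\zeta_i\zeta_l\,b_3^{jkil},\qquad\|b_3\|\le C_0\kappa .
$$
Let $q=\mathbf v(G,D/\mu)z_G|_{G=g(t,x)}$. The first terms in the expansions of $\mathbf V$ and $\mathbf V^j\mathbf V^k$ have the densities
$$J_0=\mathrm{Re}(q\bar z),\qquad\Pi_0^{jk}=\mathrm{Re}(q^j\bar q^k).$$
Two uses of the first identity in \eqref{eq:flux} show that
$$a_{jk}*\rho[\zeta_i\zeta_lb]=-\mu^{-2}a_{jkil}*\rho[b]+O(\ee).$$
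So the middle term of $\mathbf V^j\mathbf V^k$ contributes $-(2|\xi_0|\mu)^{-2}\Delta'^2a*\rho+O(\ee)$ to $\cH_{00}$. By \eqref{eq:w} and \eqref{eq:a}, for small $\kappa$,
\begin{equation}\label{eq:key}
|a_{jk}*(J^k-J_0^k)|\le C_0w+\ee,\qquad a_{jk}*(\Pi^{jk}-\Pi_0^{jk})\ge c_0w-\ee .
\end{equation}

Given $(P^0,P)\in\R\times\R^n$, put $\Theta=Pz-P^0q$. By \eqref{eq:key},
$$
\cH_{\alpha\beta}P^\alpha P^\beta\ge a_{jk}*\mathrm{Re}(\Theta^j\bar\Theta^k)+w\big(c_0|P^0|^2-C_0|P^0||P|\big)-\ee\,(|P^0|^2+|P|^2).
$$
By \eqref{eq:a} and $\ell^2\ge\kappa^{-1}\mu^{-2}$, the first term is at least $\kappa^{-1}\mu^{-2}r^{p-4}*|\Theta|^2-C_0\|\Theta(t)\|_{L^2}^2$. Now
$$|\Theta|^2\ge\tfrac12|P|^2\rho-|P^0|^2|q|^2,\qquad|q|^2=\rho[\mathbf v\cdot\mathbf v'],\qquad\|\mathbf v\cdot\mathbf v'\|\le C_0\kappa^2 .$$
Using \eqref{eq:w}, we obtain
$$
\cH_{\alpha\beta}P^\alpha P^\beta\ge w\Big((c_0-C_0\kappa)|P^0|^2-C_0|P^0||P|+\frac{|P|^2}{2\kappa}\Big)-\ee\,(|P^0|^2+|P|^2).
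$$
For small $\kappa$, this is the first assertion.

For the second, \eqref{eq:flux} and \eqref{eq:Z} give
$$
L_0(\rho Z_0+J^jZ_j)+\partial_k(J^kZ_0+\Pi^{jk}Z_j)=\rho\,\cH_{00}+2J^j\cH_{0j}+\Pi^{jk}\cH_{jk}+O(e).
$$
We integrate over $\Omega$ and use that $a_{jk}$ is even:
$$
\mathcal I=\int_\Omega\big(\rho\;a_{jk}*\Pi^{jk}-J^j\;a_{jk}*J^k\big)\les1 .
$$
Let $\mathcal I_0$ be the same integral with $J_0,\Pi_0$ in place of $J,\Pi$. By the Cauchy--Schwarz inequality, the matrix
$$\rho(x)\Pi_0(y)+\Pi_0(x)\rho(y)-J_0(x)\otimes J_0(y)-J_0(y)\otimes J_0(x)$$
is nonnegative. Since $(a_{jk})\ge-C_0I$, it follows that $-\mathcal I_0\les1$. On the other hand,
$$
\mathcal I-\mathcal I_0=\int_\Omega\Big(\rho\;a_{jk}*(\Pi^{jk}-\Pi_0^{jk})-(J^j+J_0^j)\;a_{jk}*(J^k-J_0^k)\Big).
$$
Here $|J+J_0|\le C_0\kappa\,\cK*\rho+\mu^{-1}e$, $\cK*w\le C_0w$ and $w\les\mu$. So \eqref{eq:key} gives
$$\mathcal I-\mathcal I_0\ge(c_0-C_0\kappa)\int_\Omega\rho\,w-O(1),$$
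which completes the proof.
\end{proof}

We fix $\kappa$ accordingly. By \eqref{eq:recover}, \eqref{eq:rem}, \eqref{eq:w} and Lemma \ref{convex}, $\|P_\mu U\|_{L^4}^4\les\mu^{n-1+2\delta}$. We sum over dyadic frequencies, using Bernstein's inequality for those below $1/\kappa$. The same argument applies to $V$, so
\begin{equation}\label{eq:L4}
\|P_{\le\mu}U\|_{L^4}^4+\|P_{\le\mu}V\|_{L^4}^4\les\mu^{n-1+2\delta}.
\end{equation}

\subsection*{High frequencies of $V$}

\begin{lemma}\label{high}
There is a constant $M\ge1$ such that $\int_\Omega w\,|P_{>M\mu}V|^2\les1$.
\end{lemma}

\begin{proof}
In this proof, the terms written $O(1)$ may depend on $M$. Apply \eqref{eq:freeze} to $(h,V)$, with $y=0$ and $\mathsf q$ the kernel of $P_{\le M\mu}$. It gives $[P_{>M\mu}V]_h=O(1)$. From now on we write $V$ for $P_{>M\mu}V$ and raise indices with $h$.

Let $T^{\alpha\beta}$ be the energy-momentum tensor of $V$, and integrate the divergence of $T^{\alpha\beta}Z_\beta$ over $\Omega$. By \eqref{eq:divT}, \eqref{eq:Z} and Lemma \ref{convex},
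\begin{equation}\label{eq:mor}
c_0\int_\Omega w|V|^2\le\frac12\int_\Omega\theta\,V^\alpha V_\alpha+O(1),\qquad\theta=\mathrm{tr}_h\cH .
\end{equation}
We shall integrate by parts twice on the right side.

Let $\mathcal Q_j$ be the class of finite sums of terms $c(h)\,(\partial^\gamma a*\rho[b])$ with $|\gamma|=j$, where $c$ and $b$ are smooth and independent of $\mu$ and $M$. Then $\theta\in\mathcal Q_2$. By Lemma \ref{dens}, for $j=2,3$, an element of $\mathcal Q_j$ is $O(\mu^{j-1})$. Each of its first space-time derivatives is an element of $\mathcal Q_{j+1}$ plus $O(\mu^{j-1}(|\partial h|+\ee))$. By \eqref{eq:w}, an element of $\mathcal Q_4$ is $O(\mu^2(w+\ee))$.

Write $V_\alpha=\partial_\alpha\phi+R_\alpha$ as in \eqref{eq:pot}. Since $V$ has frequencies at least $M\mu$,
$$|\phi|\le(M\mu)^{-1}\cK'*|V|,\qquad|R|\le(M\mu)^{-1}\cK'*|D_hV| .$$
Here $\cK'(y)=(M\mu)^n\cK_1(M\mu y)$, and $\cK_1$ is a fixed radial integrable function that decreases rapidly at infinity. In particular $\cK'*w\les w$, uniformly in $M\ge1$. With suitable $\theta_\alpha\in\mathcal Q_3$ and $\tilde\theta\in\mathcal Q_4$, we find
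\begin{align*}
\int_\Omega\theta\,V^\alpha V_\alpha&=\int_\Omega\theta\,V^\alpha\partial_\alpha\phi+O(1)=-\int_\Omega\theta_\alpha V^\alpha\phi+O(1)\\
&=-\frac12\int_\Omega h^{\alpha\beta}\theta_\alpha\,\partial_\beta(\phi^2)+O(1)=\int_\Omega\tilde\theta\,\phi^2+O(1).
\end{align*}
Indeed, the boundary terms are controlled by $\|V\|_{L^\infty L^2}^2$. Every other discarded term is bounded by a constant times the integral of
$$\big(|D_hV|+\mu|R|\big)\big(|V|+\mu|\phi|\big)+\big(|\partial h|+\ee\big)\big(|V|+\mu|\phi|\big)^2,$$
which is $O(1)$ by the definition of $[V]_h$. Finally,
$$
\Big|\int_\Omega\tilde\theta\,\phi^2\Big|\le CM^{-2}\int_\Omega w\;\cK'*|V|^2+O(1)\le CM^{-2}\int_\Omega w|V|^2+O(1),
$$
with $C$ independent of $M$. The last integral is finite, and for large $M$ it is absorbed by the left side of \eqref{eq:mor}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bil}]
For $\mu\le1/\kappa$, Bernstein's inequality suffices. For $\mu\ge1/\kappa$, H\"older's inequality and \eqref{eq:L4} give
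$$\int_\Omega|P_\mu U|^2|P_{\le M\mu}V|^2\les\mu^{n-1+2\delta}.$$
By \eqref{eq:recover}, \eqref{eq:rem}, \eqref{eq:w} and Lemma \ref{high}, the same bound holds with $P_{>M\mu}V$. Thus $\|\,|P_\mu U||V|\,\|_{L^2}\les\mu^{-1/2}\varpi(\mu)$, and a geometric summation over the frequencies $2^{-j}\mu$ completes the proof.
\end{proof}

\end{document}
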